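# Global biharmonic wave maps to compact manifolds with small data in critical Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that biharmonic wave maps from $\mathbb R\times\mathbb R^d$, $d\ge4$, to an arbitrary compact Riemannian manifold are globally smooth if the data are smooth and small in $\dot H^{d/2}\times\dot H^{d/2-2}$. In particular, small energy implies global regularity in the energy critical dimension $d=4$. Smallness in the larger space $\dot B^{d/2}_{2,\infty}\times\dot B^{d/2-2}_{2,\infty}$ already suffices. In the first part we extend the map by the harmonic map heat flow and obtain pointwise bounds by repeated dynamic separation. In the second part we combine these bounds with a covariant interaction Morawetz inequality.

## 1. Introduction

Let $\mathcal N$ be a compact Riemannian manifold without boundary, isometrically embedded in $\mathbb R^N$. For $u:\mathbb R\times\mathbb R^d\to\mathcal N$, define the energy
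$$\mathcal E(u)=\frac12\int_{\mathbb R^d}\big(|\partial_tu|^2+|\Delta u|^2\big)\,dx .$$
The map $u$ is called a biharmonic wave map if it is a critical point of $\iint(|\partial_tu|^2-|\Delta u|^2)\,dx\,dt$. The corresponding Cauchy problem is
$$\partial_t^2u+\Delta^2u\perp T_u\mathcal N,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).\tag{1.1}$$
This is the analogue of the wave map equation for elastic plates. The energy is conserved, and (1.1) is invariant under $u\mapsto u(\lambda^2t,\lambda x)$. Thus the critical Sobolev space is $\dot H^{d/2}\times\dot H^{d/2-2}$, and $d=4$ is the energy critical dimension.

We briefly review the Cauchy theory. Fan–Ozawa [5] gave a regularity criterion in $d=4$. Herr–Lamm–Schnaubelt [7] constructed global weak solutions into spheres. Herr–Lamm–Schmid–Schnaubelt [6] proved local well-posedness at high regularity for all compact targets, and Schmid [12] obtained global bounds in $d=1,2$. The closest result to ours is due to Schmid [13]. He proved global regularity in $d\ge3$ for data small in $\dot B^{d/2}_{2,1}\times\dot B^{d/2-2}_{2,1}$ and for a class of targets containing the spheres.

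Smallness in $\dot B^{d/2}_{2,1}$ keeps the map uniformly close to one point. Smallness in $\dot H^{d/2}$ does not, so the geometry of the whole target enters. For wave maps, the step from the Besov space [18] to the Sobolev space was made by Tao [16] for spheres and by Tataru [19] for general compact targets. For Schrödinger maps, it was made in all dimensions $d\ge2$ by Bejenaru–Ionescu–Kenig–Tataru [2] for $\mathbb S^2$, and by Li [10] for compact Kähler targets. To our knowledge, the corresponding problem for (1.1) has remained open, even for spheres and even for small energy in $d=4$. We solve it for all compact targets and all $d\ge4$.

Fix $Q\in\mathcal N$, write $H^\infty=\bigcap_kH^k(\mathbb R^d)$, and let
$$\mathcal Q=\{(f,g):\ f-Q\in H^\infty,\ g\in H^\infty,\ f(x)\in\mathcal N,\ g(x)\in T_{f(x)}\mathcal N\}.$$
We measure the data by
$$\|(f,g)\|_*=\|f-Q\|_{\dot B^{d/2}_{2,\infty}}+\|g\|_{\dot B^{d/2-2}_{2,\infty}}\lesssim\|f-Q\|_{\dot H^{d/2}}+\|g\|_{\dot H^{d/2-2}} .$$

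**Theorem 1.1.** Let $d\ge4$. There is $\epsilon_*>0$, depending only on $d$ and $\mathcal N$, with the following property. If $(u_0,u_1)\in\mathcal Q$ and $\|(u_0,u_1)\|_*\le\epsilon_*$, then (1.1) has a unique global solution with $(u,\partial_tu)\in C(\mathbb R;\mathcal Q)$. Moreover,
$$\lim_{t\to\pm\infty}\big(\|\partial_xu(t)\|_{L^\infty}+\|\partial_tu(t)\|_{L^\infty}\big)=0.\tag{1.2}$$
In particular, this holds for all data in $\mathcal Q$ that are small in $\dot H^{d/2}\times\dot H^{d/2-2}$. When $d=4$, it holds for all data in $\mathcal Q$ of small energy.

**Theorem 1.2.** The solution in Theorem 1.1 satisfies
$$\sup_{t\in\mathbb R}\|(u,\partial_tu)(t)\|_*\lesssim\|(u_0,u_1)\|_*,\qquad \partial_xu,\ \partial_tu\in L^4(\mathbb R;L^\infty_x).\tag{1.3}$$
For each integer $k_1>d/2$ there is $\epsilon_{k_1}>0$ such that, if $\|(u_0,u_1)\|_*\le\epsilon_{k_1}$, then also
$$\sup_{t\in\mathbb R}\big(\|\partial_x^2u(t)\|_{H^{k_1-2}}+\|\partial_tu(t)\|_{H^{k_1-2}}\big)<\infty.\tag{1.4}$$

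**Remark 1.1.** Only the largest dyadic piece of the data has to be small. Thus the critical Sobolev norm, and the energy when $d=4$, may be arbitrarily large.

**Remark 1.2.** As in [16], these are regularity theorems for smooth data. We do not treat the extension of the flow to rough data.

**Notations.** Repeated spatial indices are summed. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $B^\alpha=\dot B^\alpha_{2,\infty}$, and $P_k$ denotes a Littlewood–Paley projection. For $k\in\mathbb Z$, set
$$I_k=[4^{-k},4^{-k+1}],\qquad K_k(x)=2^{dk}\langle2^kx\rangle^{-2d}.$$
The curvature tensor of $\mathcal N$ is $\mathbf R$, and its second fundamental form is $A$. We denote by $\nabla$ the pullback connection, by $\nabla^a$ the collection of all spatial covariant derivatives of order $a$, and we put $\Delta_\nabla=\nabla_j\nabla_j$.

We fix an integer $\sigma_1\ge5$ and set
$$m=2d+\sigma_1,\qquad M=3m+8 .$$
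Implicit constants may depend on $d$, $\mathcal N$ and $\sigma_1$.

### 1.1. Caloric gauges

The tension field is $\tau(u)=\nabla_j\partial_ju=\Delta u-A(u)(\partial_ju,\partial_ju)$. Given a solution $u$ of (1.1), let $v(s,t,x)$ solve the heat flow
$$\partial_sv=\tau(v),\qquad v|_{s=0}=u.$$
Put $\psi_\alpha=\partial_\alpha v$ for $\alpha\in\{s,t,1,\dots,d\}$, and $\psi=(\psi_1,\dots,\psi_d)$. The torsion free identity and the commutator identity read
$$\nabla_\alpha\psi_\beta=\nabla_\beta\psi_\alpha,\qquad[\nabla_\alpha,\nabla_\beta]=\mathbf R(\psi_\alpha,\psi_\beta).\tag{1.5}$$
In terms of the symmetric operator $\mathcal LX=\Delta_\nabla X+\mathbf R(X,\psi_j)\psi_j$, they give
$$\nabla_s\psi_\alpha=\nabla_\alpha\psi_s=\mathcal L\psi_\alpha.\tag{1.6}$$

Tao's caloric gauge [17] is a frame that is parallel in $s$, so that $\nabla_s=\partial_s$. In this gauge, a section $U$ that vanishes at $s=\infty$ is minus the integral of its heat derivative. Hence
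$$|U(s)|\le\int_s^\infty|\nabla_sU|\,ds'.\tag{1.7}$$
We use the gauge only through (1.7).

Next we write (1.1) covariantly. Let $S(X,Y,Z,Z')=A(X,Y)\cdot A(Z,Z')$, a smooth tensor on $\mathcal N$. Then
$$|\Delta u|^2=|\tau(u)|^2+S(\psi_j,\psi_j,\psi_l,\psi_l).$$
The variation of $\tau$ in a direction $X$ is $\mathcal LX$. Therefore (1.1) is equivalent to
$$\nabla_t\psi_t+\mathcal L\psi_s=-\mathcal C\quad\text{at }s=0,\tag{1.8}$$
where
$$\langle\mathcal C,X\rangle=\tfrac12(\nabla_XS)(\psi_j,\psi_j,\psi_l,\psi_l)-2\big[\nabla_j\big(S(\cdot,\psi_j,\psi_l,\psi_l)\big)\big](X).$$
We use the same formula to define $\mathcal C$ for $s>0$.

In the complexified bundle $v^*T\mathcal N\otimes\mathbb C$, put $\Psi=\psi_t+i\psi_s$. By (1.6) and (1.8),
$$(\nabla_t-i\mathcal L)\Psi=W,\qquad W:=\nabla_t\psi_t+\nabla_s\psi_s,\qquad W|_{s=0}=-\mathcal C.\tag{1.9}$$
So $\Psi$ solves a covariant Schrödinger equation at every heat time, although $\mathcal N$ carries no complex structure. We call $W$ the dynamic tension field.

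### 1.2. Road map for the proof of Theorem 1.1

The guiding idea comes from Li [10]. There, quantities depending on the curvature of a general target are expanded by repeatedly integrating their heat derivatives. This procedure, called dynamic separation, reduces their control to decay estimates for the heat flow. We apply it pointwise, to products of covariant derivatives and to $W$.

**Step 1 (Section 3).** We bound all differential fields pointwise by a sequence of functions $\Theta_k$. These play the role of $|P_ku|$.

**Step 2 (Section 4).** We write $W$ as an explicit polynomial in $s$ plus a remainder. The remainder solves a heat equation with zero data, whose source is negligible at low frequencies.

**Step 3 (Section 5).** We prove $L^2_{t,x}$ bounds for the products $\Theta_j\Theta_k$ by an interaction Morawetz inequality. This inequality involves the curvature of the connection but not the connection coefficients. That is why no summability over frequencies is needed.

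**Step 4 (Section 6).** We close a bootstrap at critical regularity and then repeat the estimate at higher regularity.

Several tools are borrowed. The use of a Schrödinger equation at positive heat time, together with a parabolic equation for its error, follows Lawrie–Lührmann–Oh–Shahshahani [9]. Interaction Morawetz inequalities originate in [4], and bilinear and magnetic versions appear in [11] and [3]. They were used for Schrödinger maps by Smith [15], and for quasilinear flows by Ifrim–Tataru [8] and Shao–Zhang–Zhou [14].

## 2. Preliminaries

### 2.1. Local theory and function spaces

We use the following result of Herr–Lamm–Schmid–Schnaubelt [6].

**Proposition 2.1.** Let $(u_0,u_1)\in\mathcal Q$ and let $k>\lfloor d/2\rfloor+2$ be an integer. Then (1.1) has a unique maximal solution
$$u-u_0\in C([0,T_*);H^k)\cap C^1([0,T_*);H^{k-2}).$$
If $T_*<\infty$, then $\int_0^{T_*}\big(\|\partial_xu\|_{L^\infty}^{2k}+\|\partial_tu\|_{L^\infty}^{2k}\big)\,dt=\infty$.

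It follows that $T_*$ does not depend on $k$. By the equation, $u-Q$ is smooth in $t$ with values in $H^\infty$.

We also need three standard estimates; see [1, Chapter 2]. Here $F$ is smooth and $v\in Q+H^\infty$ takes values in $\mathcal N$:
$$\|fg\|_{B^{\alpha+\beta-d/2}}\lesssim\|f\|_{B^\alpha}\|g\|_{B^\beta},\qquad \alpha,\beta<\tfrac d2,\quad\alpha+\beta>0,\tag{2.1}$$
$$\|F(v)f\|_{B^\alpha}\lesssim(1+\|v-Q\|_{B^{d/2}})\|f\|_{B^\alpha},\qquad|\alpha|<\tfrac d2,\tag{2.2}$$
$$\|e^{s\Delta}f\|_{B^{\alpha+\theta}}\lesssim s^{-\theta/2}\|f\|_{B^\alpha},\qquad\theta\ge0.\tag{2.3}$$

### 2.2. Pointwise parabolic smoothing

We call a function $h\ge0$ *$k$-regular* if $h(x+y)\lesssim\langle2^ky\rangle^{3d}h(x)$ for all $x,y$. Such a function satisfies
$$e^{\tau\Delta}h\lesssim h,\qquad e^{\tau\Delta}h^2\lesssim h^2\qquad\text{for }0\le\tau\lesssim4^{-k}.$$
The next lemma is a form of Bernstein's method.

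**Lemma 2.1.** Let $s_0=4^{-k}/2$, let $b_0\ge1$, and let $h$ be $k$-regular. Let $V$ be a smooth section over $[s_0,8s_0]\times\mathbb R^d$ of a bundle with a metric connection. Assume that $V$ and its covariant derivatives are bounded, and that
$$|(\nabla_s-\Delta_\nabla)\nabla^bV|\lesssim2^{(b+2)k}\Big(h+\sum_{c\le b}2^{-ck}|\nabla^cV|\Big),\qquad0\le b\le b_0,$$
$$e^{\tau\Delta}|V(s_0)|^2\lesssim h^2,\qquad s_0\le\tau\le7s_0 .$$
Then $|\nabla^bV(s)|\lesssim2^{bk}h$ for $s\in I_k=[2s_0,8s_0]$ and $0\le b\le b_0$.

*Proof.* Rescale so that $s_0=1$, and put $f=\sum_{b\le b_0}b_0^{-b}(s-1)^b|\nabla^bV|^2$. We have
$$(\partial_s-\Delta)|\nabla^bV|^2=-2|\nabla^{b+1}V|^2+2\operatorname{Re}\langle(\nabla_s-\Delta_\nabla)\nabla^bV,\nabla^bV\rangle .$$
In $(\partial_s-\Delta)f$, the negative term of order $b-1$ absorbs the term in which $\partial_s$ falls on $(s-1)^b$. Hence $(\partial_s-\Delta)f\le C(f+h^2)$.

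The maximum principle gives $f(s)\lesssim e^{(s-1)\Delta}|V(1)|^2+h^2$. The right side is $\lesssim h^2$ for $s\in[2,8]$. ∎

### 2.3. A covariant interaction Morawetz inequality

Consider a Hermitian bundle with a metric connection over $[0,T]\times\mathbb R^d$. Let $F_x$ denote the curvature components $[\nabla_j,\nabla_l]$, and $F_t$ the components $[\nabla_t,\nabla_j]$. Let $V$ be a smooth section whose covariant derivatives belong to $L^\infty_tL^2_x$, and put $G=(\nabla_t-i\Delta_\nabla)V$. Define
$$e(V)=|\nabla G||V|+|G||\nabla V|+|F_x||V||\nabla V|+(|\nabla F_x|+|F_t|)|V|^2,$$
and, for $\lambda>0$,
$$[V]_\lambda^2=\sup_t\int\big(|V|^2+\lambda^{-2}|\nabla V|^2\big)dx+\int_0^T\!\!\int\big(|G||V|+\lambda^{-1}e(V)\big)dx\,dt .$$

**Lemma 2.2.** Let $d\ge3$, and let $V_1,V_2$ be two such sections, possibly of different bundles. Put
$$Z_j(x,y)=\nabla_jV_1(x)\otimes V_2(y)-V_1(x)\otimes\nabla_jV_2(y).$$
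If $\lambda_1\ge\lambda_2=r^{-1}$ and $z_0\in\mathbb R^d$, then
$$\int_0^T\!\!\iint_{|x-y-z_0|\le r}\Big(r^{-1}|Z|^2+r^{-3}|V_1(x)|^2|V_2(y)|^2\Big)dx\,dy\,dt\lesssim\lambda_1[V_1]_{\lambda_1}^2[V_2]_{\lambda_2}^2 .$$

*Proof.* Set $\rho=|V|^2$, $p_j=\operatorname{Im}\langle\nabla_jV,V\rangle$ and $T_{jl}=\operatorname{Re}\langle\nabla_jV,\nabla_lV\rangle$. Commuting $\nabla_j$ with $\nabla_t$ and with $\Delta_\nabla$ gives
$$\partial_t\rho=-2\partial_jp_j+O(|G||V|),\qquad\partial_tp_j=\partial_l\big(\tfrac12\partial_j\partial_l\rho-2T_{jl}\big)+O(e(V)).$$
Let $a(z)=(r^2+|z-z_0|^2)^{1/2}$, and define
$$\mathcal M(t)=\iint\partial_ja(x-y)\big(p_j^{(1)}(x)\rho^{(2)}(y)-\rho^{(1)}(x)p_j^{(2)}(y)\big)dx\,dy,$$
where the superscripts refer to $V_1$ and $V_2$. Integration by parts yields
$$\mathcal M'=\iint\Big(2\partial_j\partial_la\,\big(T^{(1)}_{jl}\rho^{(2)}+\rho^{(1)}T^{(2)}_{jl}-2p_j^{(1)}p_l^{(2)}\big)-\Delta^2a\,\rho^{(1)}\rho^{(2)}\Big)+\mathrm{Err}.$$
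Since $|\partial a|\le1$, both $\sup_t|\mathcal M|$ and $\int_0^T|\mathrm{Err}|\,dt$ are $\lesssim\lambda_1[V_1]^2_{\lambda_1}[V_2]^2_{\lambda_2}$.

We have $\langle\nabla_jV,V\rangle=\frac12\partial_j\rho+ip_j$. So, after symmetrization in $j,l$, the bracket multiplying $2\partial_j\partial_la$ equals $\operatorname{Re}\langle Z_j,Z_l\rangle+\frac12\partial_j\rho^{(1)}\partial_l\rho^{(2)}$. Integrating the last term by parts, we obtain
$$\mathcal M'=2\iint\Big(\partial_j\partial_la\operatorname{Re}\langle Z_j,Z_l\rangle-\Delta^2a\,\rho^{(1)}\rho^{(2)}\Big)+\mathrm{Err}.$$
Finally, the Hessian of $a$ is at least $r^2a^{-3}\,\mathrm{Id}$, and
$$-\Delta^2a=(d-1)(d-3)a^{-3}+6(d-3)r^2a^{-5}+15r^4a^{-7}.$$
Integration in $t$ proves the lemma. ∎

## 3. Decay estimates of heat flows

### 3.1. Weights

A *field of weight $w$* is a component of $\nabla^{w-1}\psi$ with $w\ge1$, or of $\nabla^{w-2}\psi_t$ with $w\ge2$. Let $U_w$ be the collection of all fields of weight $w$. Since $\psi_s=\nabla_j\psi_j$, we have $|\nabla^a\Psi|\lesssim|U_{a+2}|$. Define
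$$\mathfrak m_w=\sum_{p\ge1}\ \sum_{w_1+\dots+w_p=w}|U_{w_1}|\cdots|U_{w_p}|,$$
and let $\mathfrak n_w$ be the part of this sum with $p\ge2$.

A *monomial* is a section $T(v)(X_1,\dots,X_p)$, where the $X_i$ are fields and $T$ is a smooth $T\mathcal N$-valued tensor on $\mathcal N$. Its weight is the sum of the weights of the $X_i$. We use two classes:

- $\mathcal P_w$ is the complex span of the monomials of weight $w$ with $p\ge3$.
- $\mathcal P^0_w\subset\mathcal P_w$ is spanned by those in which every field has weight at most $w-3$.

A monomial of weight $w$ with $p\ge4$ automatically lies in $\mathcal P_w^0$. Note also that $\mathcal C\in\mathcal P_4$. We write $D=\nabla_s-\mathcal L$.

**Lemma 3.1.**

1. $\nabla_j$ maps $\mathcal P_w$ to $\mathcal P_{w+1}$ and $\mathcal P_w^0$ to $\mathcal P_{w+1}^0$.
2. The components of $(\nabla_s-\Delta_\nabla)U_w$ lie in $\mathcal P_{w+2}$. Moreover, $|\nabla_sU_m|\lesssim|\nabla^m\Psi|+\mathfrak n_{m+2}$.
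3. $D$ maps $\mathcal P_w$ to $\mathcal P^0_{w+2}$.
4. $DW\in\mathcal P_6^0$.
5. The components of $(\nabla_t-i\Delta_\nabla)\nabla^a\Psi-\nabla^aW$ lie in $\mathcal P_{a+4}$.

*Proof.* Part 1 is the Leibniz rule. Parts 2 and 5 follow by differentiating (1.6) and (1.9), since every commutator from (1.5) introduces two more fields. For the inequality in part 2 we use $\nabla_s\psi_j=\nabla_j\psi_s$ and $\nabla_s\psi_t=\mathcal L\psi_t$.

For part 3, apply $D$ to a monomial of weight $w$ with $p\ge3$. Consider the terms in which a derivative falls on $T(v)$, or $\nabla_s-\Delta_\nabla$ falls on one field, or the curvature term of $\mathcal L$ appears. By part 2, all of these have at least four fields. In every other term, $\nabla_j$ falls once on each of two different fields. The original fields have weight at most $w-2$, so the new ones have weight at most $w-1=(w+2)-3$.

For part 4, let $\alpha\in\{s,t\}$. By (1.5) and (1.6), with no summation in $\alpha$,
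$$D\nabla_\alpha\psi_\alpha=[\nabla_\alpha,\mathcal L]\psi_\alpha+\mathbf R(\psi_s,\psi_\alpha)\psi_\alpha .$$
Furthermore,
$$\begin{aligned}[\nabla_\alpha,\mathcal L]X={}&\mathbf R(\psi_\alpha,\psi_j)\nabla_jX+\nabla_j\big(\mathbf R(\psi_\alpha,\psi_j)X\big)+(\nabla_{\psi_\alpha}\mathbf R)(X,\psi_j)\psi_j\\&+\mathbf R(X,\nabla_j\psi_\alpha)\psi_j+\mathbf R(X,\psi_j)\nabla_j\psi_\alpha .\end{aligned}$$
For $X=\psi_\alpha$, the weights of the fields in each term are $(3,2,1)$, $(2,2,2)$ or $(2,2,1,1)$. ∎

### 3.2. Global evolution of heat flows

From now on, $u$ is a solution on $[0,T]$ with $(u,\partial_tu)\in C([0,T];\mathcal Q)$. Put
$$\eta(t)=\|(u,\partial_tu)(t)\|_*,\qquad\eta=\sup_{[0,T]}\eta(t).$$
Throughout Sections 3–5 we assume that $\eta$ is sufficiently small. For $0\le\sigma\le\sigma_1+1$, define
$$x_\sigma(t)=\sup_{s>0}s^{(m+2-d/2-\sigma)/2}\|\nabla^m\Psi(s,t)\|_{L^2},\qquad X_\sigma=\sup_{[0,T]}x_\sigma(t).$$

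**Proposition 3.1.** The heat flow is global, and $v-Q$ is a smooth map from $[0,\infty)\times[0,T]$ to $H^\infty$. For $r\in\{2,\infty\}$ and $w>d/r$,
$$\|\mathfrak m_w(s,t)\|_{L^r}\lesssim_w\eta(t)s^{-(w-d/r)/2},\qquad\|\mathfrak n_w(s,t)\|_{L^r}\lesssim_w\eta(t)^2s^{-(w-d/r)/2}.\tag{3.1}$$
All the $X_\sigma$ are finite, and
$$x_0(t)\lesssim\eta(t)\lesssim x_0(t)+\eta(t)^2.\tag{3.2}$$

*Proof.* By the classical local theory, the heat flow exists in $Q+H^\infty$ and depends smoothly on $t$, for as long as $\partial_xv$ stays bounded. Fix $t$ and write $\eta$ for $\eta(t)$. With $q=\partial_tv$, the extrinsic equations are
$$(\partial_s-\Delta)v=N_v:=-A(v)(\partial_jv,\partial_jv),$$
$$(\partial_s-\Delta)q=N_q:=-2A(v)(\partial_jq,\partial_jv)-(\partial_qA)(v)(\partial_jv,\partial_jv).$$

**Step 1. The critical bound.** Set
$$z_\theta(s)=s^{\theta/2}\big(\|v-Q\|_{B^{d/2+\theta}}+\|q\|_{B^{d/2-2+\theta}}\big).$$
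Suppose that $z_0+z_{3/4}\le z\le1$ up to heat time $s$. By (2.1) and (2.2),
$$\|N_v\|_{B^{d/2-1/2}}+\|N_q\|_{B^{d/2-5/2}}\lesssim z^2s^{-3/4}.$$
The products used here are
$$B^{d/2-1/4}\cdot B^{d/2-1/4},\qquad B^{d/2-9/4}\cdot B^{d/2-1/4},\qquad B^{d/2-5/4}\cdot\big(B^{d/2-1}\cdot B^{d/2-1/4}\big).$$
All of them are admissible in (2.1) when $d\ge4$.

For $0\le\theta\le5/4$, the Duhamel formula and (2.3) now give
$$s^{\theta/2}\Big(\|v-Q-e^{s\Delta}(u-Q)\|_{B^{d/2+\theta}}+\|q-e^{s\Delta}\partial_tu\|_{B^{d/2-2+\theta}}\Big)\lesssim z^2.\tag{3.3}$$
By continuity in $s$, we may take $z\lesssim\eta$. Then $z_\theta\lesssim\eta$ for $0\le\theta\le5/4$. Interpolation between $\theta=3/4$ and $\theta=5/4$ gives $\|\partial_xv\|_{L^\infty}\lesssim\eta s^{-1/2}$, so the flow is global.

**Step 2. Higher derivatives.** We claim that $z_\theta\lesssim_\theta\eta$ for every $\theta\ge0$. By scaling, it suffices to prove this at $s=1$. For $s\in[\frac12,1]$ and $\alpha\ge d/2$, the Moser product and composition estimates give
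$$\|N_v\|_{B^\alpha}\lesssim\eta\big(\|v-Q\|_{B^\alpha}+\|v-Q\|_{B^{\alpha+1}}\big).$$
So the Duhamel formula improves a bound in $B^{\alpha+1}$ to a bound in $B^{\alpha+3/2}$ on a slightly shorter interval. Iteration proves the claim for $v$.

The equation for $q$ is linear, and its coefficients are now smooth. Thus
$$\|P_kN_q\|_{L^2}\lesssim2^{-(\alpha-1)k}\|q\|_{B^{d/2-2}\cap B^\alpha},\qquad k\ge0,\quad\alpha>\tfrac d2-2 .$$
The same iteration applies to the frequencies $k\ge0$ of $q$. The frequencies $k<0$ are controlled by $z_0$.

By Bernstein's inequality, it follows that
$$\|\partial_x^wv\|_{L^r}+\|\partial_x^{w-2}q\|_{L^r}\lesssim\eta s^{-(w-d/r)/2},\qquad2\le r\le\infty,\quad w>d/r,$$
where the second term is omitted for $w=1$.

The difference between $U_w$ and $(\partial_x^wv,\partial_x^{w-2}q)$ is a sum of products of at least two such derivatives. These products have total weight $w$ and bounded coefficients. Hölder's inequality with exponents $rw/w_i$ proves (3.1), and hence $x_0\lesssim\eta$.

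The finiteness of $X_\sigma$ follows from (3.1) for $s\ge1$, and from the smoothness of $v$ for $s\le1$.

**Step 3. The converse bound.** By (1.7), Lemma 3.1(2) and (3.1),
$$\|U_m(s)\|_{L^2}\lesssim(x_0+\eta^2)s^{-(m-d/2)/2}.$$
By Step 2, the same bound holds for $\partial_x^mv$ and $\partial_x^{m-2}q$. Take $s=4^{-k}$ and apply (3.3) with $\theta=0$. This gives
$$2^{dk/2}\|P_ke^{s\Delta}(u-Q)\|_{L^2}+2^{(d/2-2)k}\|P_ke^{s\Delta}\partial_tu\|_{L^2}\lesssim x_0+\eta^2 .$$
The multiplier $e^{s\Delta}$ is boundedly invertible on the support of $P_k$. So (3.2) follows. ∎

### 3.3. Pointwise estimates

We introduce a Peetre type maximal function and a local average:
$$\Theta_k(t,x)=\sup_{s\in I_k}\ \sup_{y\in\mathbb R^d}\ \langle2^ky\rangle^{-d}\sum_{w=m}^M2^{-wk}\mathfrak m_w(s,t,x+y),$$
$$\Phi_k(t,x)=2^{-(m+2)k}\Big(\frac1{|I_k|}\int_{I_k}K_k*|\nabla^m\Psi(s,t)|^2(x)\,ds\Big)^{1/2}.$$
For $h=\Theta_k$ and for $h=\Phi_k$, we have
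$$h(x+y)\lesssim\langle2^ky\rangle^dh(x).\tag{3.4}$$
By (3.1), $\Theta_k\lesssim\eta$. We also put
$$\Lambda_l=\sum_{j\le l}2^j\Theta_j,\qquad\Lambda'_l=\sum_{j\le l}2^{2j}\Theta_j .$$

**Lemma 3.2.** Let $s\in I_k$. For $1\le w\le M$,
$$\mathfrak m_w(s)\lesssim\sum_{l\le k}2^{wl}\Theta_l.\tag{3.5}$$
Let $\Pi=|U_{w_1}|\cdots|U_{w_p}|$ have total weight $w$, with all $w_i\le M$. Then
$$\Pi(s)\lesssim\eta\sum_{l\le k}2^{wl}\Theta_l\qquad\text{if }p\ge2,\tag{3.6}$$
$$\Pi(s)\lesssim\sum_{l\le k}2^{(w-2)l}\Theta_l\Lambda_l^2\qquad\text{if }p\ge3,\tag{3.7}$$
$$\Pi(s)\lesssim\sum_{l\le k}2^{(w-3)l}\Theta_l\Lambda_l\Lambda'_l\qquad\text{if }p\ge3\text{ and all }w_i\le w-3.\tag{3.8}$$

*Proof.* For $w\ge m$, (3.5) holds by definition. By Lemma 3.1(2), $|\partial_s\mathfrak m_w|\lesssim\mathfrak m_{w+2}$ almost everywhere, and by (3.1), $\mathfrak m_w\to0$ as $s\to\infty$. Hence
$$\mathfrak m_w(s)\lesssim\int_s^\infty\mathfrak m_{w+2}\,ds'.$$
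Downward induction on $w$ proves (3.5).

Now insert (3.5) into each factor of $\Pi$, and let $l$ be the largest of the summation indices. The factor carrying this index contributes $2^{w_il}\Theta_l$. Every other factor contributes at most $2^{(w_i-1)l}\Lambda_l$, and $\Lambda_l\lesssim\eta2^l$. This gives (3.6) and (3.7).

For (3.8), the other factors have total weight at least three. If one of them has weight $w_i\ge2$, we bound it by $2^{(w_i-2)l}\Lambda'_l$. Otherwise there are at least three of them, and we use
$$\Lambda_l^2\le2\sum_{j\le l}2^j\Theta_j\Lambda_j\lesssim\eta\Lambda'_l .\qquad∎$$

The next proposition shows that the single quantity $\nabla^m\Psi$ controls all the others.

**Proposition 3.2.** With $\gamma=m-d$, we have the pointwise bound
$$\Theta_k\lesssim\sum_{l\in\mathbb Z}2^{-\gamma|k-l|}\Phi_l.\tag{3.9}$$
Consequently, for $0\le\sigma\le\sigma_1+1$,
$$\|\Theta_k\|_{L^\infty_tL^2_x}+2^{-dk/2}\|\Theta_k\|_{L^\infty_{t,x}}\lesssim2^{-(d/2+\sigma)k}X_\sigma.\tag{3.10}$$

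*Proof.* We apply Lemma 2.1 with $V=U_m$, $b_0=M-m$ and
$$h=\sum_{l\le k+1}2^{ml}\big(2^{d(k-l)/2}\Phi_l+\eta\Theta_l\big).$$
The function $h$ satisfies (3.4). Since $\nabla^bV=U_{m+b}$, the first hypothesis follows from Lemma 3.1(2) and (3.6).

For the second hypothesis, (1.7), Lemma 3.1(2) and (3.6) give
$$|U_m(s_0)|\lesssim\sum_{l\le k+1}\int_{I_l}|\nabla^m\Psi|\,ds+\eta\sum_{l\le k+1}2^{ml}\Theta_l .$$
For $\tau\sim4^{-k}$ and $l\le k+1$, the kernel of $e^{\tau\Delta}$ is $\lesssim2^{d(k-l)}K_l$. Minkowski's inequality then yields $e^{\tau\Delta}|U_m(s_0)|^2\lesssim h^2$.

Thus $|U_w(s)|\lesssim2^{(w-m)k}h$ for $s\in I_k$ and $m\le w\le M$. By (3.6), $\mathfrak n_w(s)$ obeys the same bound. Therefore $\Theta_k\lesssim2^{-mk}h$, which implies
$$\Theta_k\le C\sum_l2^{-\gamma|k-l|}\Phi_l+C\eta\sum_l2^{-m|k-l|}\Theta_l .$$
The quantity $\Theta_k^*=\sup_l2^{-\gamma|k-l|}\Theta_l$ is finite. Since $m>\gamma$, it satisfies
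$$\Theta_k^*\le C\sum_l2^{-\gamma|k-l|}\Phi_l+C'\eta\,\Theta_k^* .$$
This proves (3.9) for small $\eta$.

By definition, $\|\Phi_l\|_{L^\infty_tL^2_x}\lesssim2^{-(d/2+\sigma)l}X_\sigma$. Since $\gamma=d+\sigma_1>d/2+\sigma_1+1$, the $L^2$ bound in (3.10) follows from (3.9). The $L^\infty$ bound then follows from (3.4). ∎

## 4. Dynamic separation of the tension field

Put $\Xi_l=2^l\Theta_l\Lambda_l\Lambda'_l$, and define
$$H_k=\sum_{l\le k+2}2^{(2m+2)(l-k)}\Xi_l+\sum_{l>k+2}2^{(l-k)/2}K_k*\Xi_l .$$
By (3.4), $\Xi_l$ is $l$-regular and $H_k$ is $k$-regular.

**Proposition 4.1.** For $s\in I_k$ and $0\le b\le m+2$,
$$|\nabla^bW(s)|\lesssim\sum_{l\le k}2^{(b+2)l}\Theta_l\Lambda_l^2+2^{bk}H_k.\tag{4.1}$$

*Proof.* **Step 1. Separation.** Define
$$F_0=-\mathcal C,\qquad F_1=DW-DF_0,\qquad F_{n+1}=-\frac{DF_n}{n+1}\quad(n\ge1).$$
By Lemma 3.1, $F_n\in\mathcal P_{4+2n}$ and $DF_m\in\mathcal P^0_{6+2m}$. Write
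$$W=\sum_{n=0}^ms^nF_n+\widetilde W,$$
where each $F_n$ is evaluated at the current heat time $s$.

We have $D(s^nF_n)=ns^{n-1}F_n+s^nDF_n$, so the resulting sum telescopes. Together with (1.9), this gives
$$D\widetilde W=\mathcal S:=-s^mDF_m,\qquad\widetilde W|_{s=0}=0.\tag{4.2}$$

By (3.7), each $|\nabla^b(s^nF_n)|$ is bounded by the first term on the right of (4.1). By (3.8), for $s\in I_k$ and $b\le m+2$,
$$|\nabla^b\mathcal S(s)|\lesssim2^{(b+2)k}\sum_{l\le k}2^{(2m+2)(l-k)}\Xi_l.\tag{4.3}$$
All weights occurring here are at most $3m+8=M$.

**Step 2. The size of the remainder.** By (3.1), $|\psi|^2\lesssim\eta^2/s$. For small $\eta$, Kato's inequality and (4.2) give, in the sense of distributions,
$$(\partial_s-\Delta)|\widetilde W|\le\frac1{4s}|\widetilde W|+|\mathcal S|.$$
Since $v$ is smooth, $\|\widetilde W(s)\|_{L^\infty}=O(s)$ as $s\to0$. Thus, with $s_0=4^{-k}/2$,
$$|\widetilde W(s_0)|\le\int_0^{s_0}(s_0/s')^{1/4}e^{(s_0-s')\Delta}|\mathcal S(s')|\,ds'.$$
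Split the integral into the intervals $I_{k'}$ with $k'\ge k+1$, and use (4.3). We obtain
$$|\widetilde W(s_0)|\lesssim\sum_{k'\ge k+1}\ \sum_{l\le k'}2^{(k'-k)/2}\,2^{(2m+2)(l-k')}\sup_{s'\in I_{k'},\,s'<s_0}e^{(s_0-s')\Delta}\Xi_l .$$
There are two cases.

- If $l\le k+2$, the supremum is $\lesssim\Xi_l$, because $\Xi_l$ is $l$-regular.
- If $l>k+2$, then $k'\ge l$ forces $s_0-s'\sim4^{-k}$. So the supremum is $\lesssim K_k*\Xi_l$.

Summing over $k'$ gives $|\widetilde W(s_0)|\lesssim H_k$.

**Step 3. Derivatives of the remainder.** Differentiating (4.2) and using (1.5), we find
$$|(\nabla_s-\Delta_\nabla)\nabla^b\widetilde W|\lesssim|\nabla^b\mathcal S|+\sum_{c\le b}\mathfrak m_{b-c+2}|\nabla^c\widetilde W|.$$
By (3.1), (4.3) and Step 2, Lemma 2.1 applies with $V=\widetilde W$ and $h=H_k$. It gives $|\nabla^b\widetilde W|\lesssim2^{bk}H_k$ on $I_k$, which completes the proof. ∎

## 5. Bilinear estimates in the Schrödinger direction

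Let $\sigma\in\{0,\sigma_1\}$, and put $\beta_k=2^{-(d/2+\sigma)k}$. All space-time norms in this section are taken over $[0,T]\times\mathbb R^d$. A superscript $y$ denotes spatial translation by $y$. Define
$$Y_\sigma=Y_\sigma(T)=\sup_{j\le k}\ \sup_{y\in\mathbb R^d}\ 2^{(j+k)/2}\beta_k^{-1}\|\Theta_j^y\Theta_k\|_{L^2_{t,x}} .$$
By (3.10), at each fixed time and for $j\le k$,
$$2^{(j+k)/2}\beta_k^{-1}\|\Theta_j^y\Theta_k\|_{L^2_x}\lesssim\eta X_{\sigma+1}<\infty .$$
Hence $T'\mapsto Y_\sigma(T')$ is finite and continuous on $[0,T]$, and it vanishes at $T'=0$.

### 5.1. The nonlinear terms

**Lemma 5.1.** For all $k,l\in\mathbb Z$ and $y\in\mathbb R^d$,
$$\|\Lambda_l^y\Theta_k\|_{L^2_{t,x}}+2^{-k}\|(\Lambda'_l)^y\Theta_k\|_{L^2_{t,x}}\lesssim\beta_kY_\sigma.\tag{5.1}$$
Moreover,
$$\iint H_k\Theta_k\,dx\,dt\lesssim2^{2k}\beta_k^2Y_\sigma^2.\tag{5.2}$$

*Proof.* The left side of (5.1) is at most
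$$Y_\sigma\sum_{j\in\mathbb Z}\big(2^{(j-k)/2}+2^{3(j-k)/2}\big)\beta_{\max(j,k)} .$$
Since $d\ge4$, we have $\beta_j\le2^{-2(j-k)}\beta_k$ for $j\ge k$. This proves (5.1).

By Cauchy–Schwarz and (5.1),
$$\iint\Xi_l^y\Theta_k\le2^l\|\Theta_l\Lambda_l\|_{L^2_{t,x}}\|(\Lambda_l')^y\Theta_k\|_{L^2_{t,x}}\lesssim2^{l+k}\beta_l\beta_kY_\sigma^2 .$$
The kernels $K_k$ have uniformly bounded integrals. Therefore
$$\iint H_k\Theta_k\lesssim2^{2k}\beta_kY_\sigma^2\Big(\sum_{l\le k+2}2^{(2m+3)(l-k)}\beta_l+\sum_{l>k+2}2^{3(l-k)/2}\beta_l\Big).$$
Both sums are $\lesssim\beta_k$, which gives (5.2). ∎

**Lemma 5.2.** For $s\in I_k$ and $a\in\{m-1,m,m+1\}$,
$$[\nabla^a\Psi(s)]_{2^k}\lesssim2^{(a+2)k}\beta_k(X_\sigma+Y_\sigma).\tag{5.3}$$
In addition,
$$X_\sigma\lesssim x_\sigma(0)+Y_\sigma.\tag{5.4}$$

*Proof.* Let $V=\nabla^a\Psi(s)$ and $G=(\nabla_t-i\Delta_\nabla)V$. By the definition of $\Theta_k$,
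$$|V|+2^{-k}|\nabla V|\lesssim2^{(a+2)k}\Theta_k .$$
Thus (3.10) controls the first term in $[V]^2_{2^k}$.

By Lemma 3.1(5), (3.7) and Proposition 4.1,
$$|G|+2^{-k}|\nabla G|\lesssim\sum_{l\le k}2^{(a+2)l}\Theta_l\Lambda_l^2+2^{ak}H_k .$$
By (5.1), $\iint\Theta_l\Lambda_l^2\Theta_k\lesssim\beta_l\beta_kY_\sigma^2$. Since $a+2>d/2+\sigma$, the sum over $l\le k$ converges geometrically. Together with (5.2), this gives
$$\iint\big(|G|+2^{-k}|\nabla G|\big)\big(|V|+2^{-k}|\nabla V|\big)\lesssim2^{2(a+2)k}\beta_k^2Y_\sigma^2.\tag{5.5}$$

The curvature of the bundle is $\mathbf R(\psi_\alpha,\psi_\beta)$. By (3.5),
$$|F_x|+2^{-k}\big(|\nabla F_x|+|F_t|\big)\lesssim\Lambda_k^2 .$$
Hence the curvature terms in $[V]^2_{2^k}$ are $\lesssim2^{2(a+2)k}\|\Lambda_k\Theta_k\|^2_{L^2_{t,x}}$. By (5.1), this is bounded by the right side of (5.5). So (5.3) holds.

Finally, $\frac d{dt}\|V\|_{L^2}^2=2\operatorname{Re}\int\langle G,V\rangle\,dx$. Take $a=m$, integrate in $t$, use (5.5), and take the supremum over $s$. This proves (5.4). ∎

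### 5.2. The bilinear bound

**Proposition 5.1.** For $\sigma\in\{0,\sigma_1\}$,
$$Y_\sigma\lesssim(X_0+Y_0)(X_\sigma+Y_\sigma).\tag{5.6}$$

*Proof.* Denote the right side of (5.6) by $\kappa$. Let $j\le k$, $s\in I_k$ and $s'\in I_j$. Set
$$V_1=\nabla^{m-1}\Psi(s),\qquad V_2=\nabla^m\Psi(s').$$
With $Z$ as in Lemma 2.2,
$$|\nabla V_1(x)||V_2(y)|\le|Z(x,y)|+|V_1(x)||\nabla V_2(y)|.$$

We apply Lemma 2.2 with $\lambda_1=2^k$ and $r=2^{-j}$ twice. For the pair $(V_1,V_2)$ we keep the first term of that lemma, and for the pair $(V_1,\nabla V_2)$ we keep the second. This yields
$$\int_0^T\!\!\iint_{|x-y-z_0|\le2^{-j}}|\nabla V_1(x)|^2|V_2(y)|^2\lesssim2^{k-j}[V_1]_{2^k}^2\Big([V_2]_{2^j}^2+2^{-2j}[\nabla V_2]_{2^j}^2\Big).$$
Use (5.3) with exponent $\sigma$ for $V_1$, and with exponent $0$ for $V_2$ and $\nabla V_2$. Uniformly in $z_0$, the right side is
$$\lesssim2^{2(m+2)(j+k)}\,2^{-dj}\,2^{-j-k}\beta_k^2\,\kappa^2 .$$

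The integral $\int(\Phi_j^y\Phi_k)^2\,dx$ is the average over $s,s'$ of the pairing of the two normalized densities against a translate of $K_j*K_k$. We have $K_j*K_k\lesssim K_j$. Moreover, $K_j$ is dominated by a summable combination of translates of $2^{dj}1_{\{|z|\le2^{-j}\}}$. Consequently,
$$\|\Phi_j^y\Phi_k\|_{L^2_{t,x}}\lesssim2^{-(j+k)/2}\beta_{\max(j,k)}\,\kappa .$$
By symmetry, this holds for all $j,k\in\mathbb Z$ and all $y$.

When either index changes by one, the right side changes by a factor of at most $2^{d/2+\sigma+1/2}$. Since $\gamma>d/2+\sigma+1/2$, (3.9) transfers the same bound to $\Theta_j^y\Theta_k$. This is (5.6). ∎

## 6. Proof of Theorems 1.1 and 1.2

By time reversal, it suffices to consider $t\ge0$. Let $u$ be the maximal solution from Proposition 2.1, and put $\epsilon=\|(u_0,u_1)\|_*$. We may assume $\epsilon>0$. We take $\epsilon$ sufficiently small depending on $d$, $\mathcal N$ and $\sigma_1$.

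### 6.1. The critical bound

The function $\eta(t)$ is continuous on $[0,T_*)$. Suppose that $\eta\le\epsilon^{2/3}$ on $[0,T]$ for some $T<T_*$. Then Sections 3–5 apply, and $X_0\lesssim\eta$ by (3.2).

Applying (5.6) on each subinterval $[0,T']$ gives $Y_0(T')\lesssim(\eta+Y_0(T'))^2$. Since $Y_0$ is continuous and starts from zero,
$$Y_0\lesssim\eta^2.\tag{6.1}$$
Now (3.2), (5.4) and (6.1) imply
$$\eta\lesssim X_0+\eta^2\lesssim x_0(0)+\eta^2\lesssim\epsilon+\eta^2 .$$
Thus $\eta\lesssim\epsilon$, which improves the assumption. By continuity,
$$\sup_{0\le t<T_*}\eta(t)\lesssim\epsilon,\qquad X_0\lesssim\epsilon,\qquad Y_0\lesssim\epsilon^2,\tag{6.2}$$
uniformly in $T<T_*$.

### 6.2. Higher regularity and global existence

Take $\sigma=\sigma_1$ in (5.6). By (6.2), $Y_{\sigma_1}\lesssim\epsilon(X_{\sigma_1}+Y_{\sigma_1})$. Both quantities are finite, so $Y_{\sigma_1}\lesssim\epsilon X_{\sigma_1}$. Then (5.4) gives
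$$X_{\sigma_1}+Y_{\sigma_1}\lesssim x_{\sigma_1}(0)<\infty,\tag{6.3}$$
again uniformly in $T<T_*$. In the rest of the proof, $C_0$ denotes constants that may depend on the data but not on $T$.

Let $s\to0$ in (3.5). Ordinary derivatives of $u$ are sums of products of fields with bounded coefficients. Hence, for $1\le w\le M$,
$$|\partial_x^wu|+|\partial_x^{w-2}\partial_tu|\lesssim\mathfrak m_w|_{s=0}\lesssim\sum_{l\in\mathbb Z}2^{wl}\Theta_l,\tag{6.4}$$
where the second term is omitted for $w=1$. By (3.10), (6.2) and (6.3),
$$\|\Theta_l\|_{L^\infty_{t,x}}+2^{dl/2}\|\Theta_l\|_{L^\infty_tL^2_x}\le C_0\min(1,2^{-\sigma_1l}).\tag{6.5}$$

Since $\sigma_1\ge5$, (6.4) and (6.5) show that $\mathfrak m_w|_{s=0}$ is bounded on $[0,T_*)\times\mathbb R^d$ for $1\le w\le4$. In particular, $\partial_xu$ and $\partial_tu$ are bounded. Proposition 2.1 now gives $T_*=\infty$, and it also gives uniqueness. The choice $\sigma_1=5$ determines $\epsilon_*$.

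### 6.3. Uniform Sobolev bounds and asymptotic behavior

The first assertion in (1.3) is (6.2). For the second, (3.4) gives
$$\|\Theta_l\|_{L^4_tL^\infty_x}^2\lesssim2^{dl/2}\|\Theta_l^2\|_{L^2_{t,x}}\lesssim2^{-l}\min\big(Y_0,\,2^{-\sigma_1l}Y_{\sigma_1}\big).$$
Thus, by (6.4), for $w=1,2$,
$$\big\|\mathfrak m_w|_{s=0}\big\|_{L^4_tL^\infty_x}\le C_0\sum_{l\in\mathbb Z}2^{(w-1/2)l}\min(1,2^{-\sigma_1l/2})<\infty .$$
This completes the proof of (1.3).

By (1.8), we have $|\partial_t^2u|\lesssim\mathfrak m_4|_{s=0}$, and also $|\partial_x\partial_tu|\lesssim\mathfrak m_3|_{s=0}$. Both are bounded. So the function
$$t\mapsto\|\partial_xu(t)\|_{L^\infty}+\|\partial_tu(t)\|_{L^\infty}$$
is Lipschitz. It also belongs to $L^4$, so it tends to zero. This proves (1.2).

Finally, given an integer $k_1>d/2$, choose $\sigma_1=\max(5,k_1)$. By (6.4) and (6.5),
$$\|\partial_x^{k_1}u(t)\|_{L^2}+\|\partial_x^{k_1-2}\partial_tu(t)\|_{L^2}\le C_0\sum_{l\in\mathbb Z}2^{(k_1-d/2)l}\min(1,2^{-\sigma_1l})<\infty,$$
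uniformly in $t$. Interpolation with the conserved energy gives (1.4). ∎
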